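\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, mathtools, a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\mf}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title[Representation numbers and successive minima]{Representation numbers of quadratic forms with arbitrary successive minima and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a positive definite integral quadratic form in $m\geq 2n+3$ variables. We prove an asymptotic formula for the number of representations of an $n$-ary form $T$ by $S$ which saves a power of $\det T$ and needs no assumption on the successive minima of $T$. The main term comes from the Eisenstein part of a Fourier--Jacobi coefficient of the theta series, and the error is estimated after the degenerate cusps have been removed by a differential operator. As applications, we show that every $T$ which is represented at all has $\asymp(\det T)^{(m-n-1)/2}$ representations, that the reduced forms represented by $S$ are described by finitely many computable congruences and inequalities, and that it is decidable whether $S$ is $n$-regular.
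\end{abstract}
\maketitle

\section{Introduction}

Let $S$ and $T$ be positive definite half-integral matrices of sizes $m$ and $n$, and let $A(S,T)$ be the number of integral matrices $x$ with $S[x]:=x^tSx=T$. Siegel's theorem \cite{Si} expresses the average of $A(S,T)$ over the genus of $S$ as a product of local densities. It is a classical problem to find the size of $A(S,T)$ itself, for fixed $S$ and large $T$.

Raghavan \cite{Ra} showed that the genus average is the main term if $m\geq 2n+3$ and the successive minima of $T$ are large and of comparable size. The second restriction was removed for $n=2$ and in some further cases by Kitaoka (see \cite{KiT}, and also \cite{BR}). For large $m$ it was weakened by Dietmann--Harvey \cite{DH} and Brandes \cite{Br}. Hsia, Kitaoka and Kneser \cite{HKK} proved a local--global principle for $m\geq 2n+3$ when only the minimum of $T$ is assumed to be large. For primitive representations, Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW}, continuing the work of Ellenberg and Venkatesh \cite{EV}, obtained an asymptotic formula for all $m\geq n+3$ which saves a small power of the minimum.

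None of these asymptotic formulas applies when $\det T$ grows and the minimum stays bounded. In that situation the genus average is the wrong main term: it can be large although $S$ does not even represent the minimum of $T$. For binary $T$ and even unimodular $S$, B\"ocherer and Das \cite{BD} use instead the Eisenstein part of a Fourier--Jacobi coefficient of the theta series.

The purpose of this paper is to give a formula which holds for all $T$, in every degree and for every $S$ with $m\geq 2n+3$. Let $T$ be Minkowski reduced with diagonal entries $t_1\leq\dots\leq t_n$, and let $T_j$ be its upper left $j\times j$ block. For a representation $x'$ of $T_j$ by $S$, let $\alpha_p(x',T)$ be the $p$-adic density of the ways to complete $x'$ to a representation of $T$. We put
\begin{equation}\label{Mj}
M_j(S,T):=\frac{c_n}{c_j}\,\frac{(\det T)^{(m-n-1)/2}}{(\det T_j)^{(m-j-1)/2}}\sum_{S[x']=T_j}\ \prod_p\alpha_p(x',T),
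\end{equation}
with the constants $c_j$ of \eqref{cn}. Our main result, Theorem~\ref{asymp}, says that
\begin{equation}\label{main}
A(S,T)=M_j(S,T)\left(1+O_{S,\kappa}\big(t_{j+1}^{-\kappa}\big)\right)\qquad\Big(0<\kappa<\frac{m-2n-2}{4}\Big)
\end{equation}
for every reduced $T$ and every $0\leq j\leq n-1$. The implied constant does not depend on $T_j$. For $j=0$ the main term is Siegel's average. For $j=n-1$ the relative error is $O((\det T)^{-\kappa/n})$, whatever the shape of $T$. We do not claim that the exponent $\kappa$ is best possible.

\subsection*{Applications:} The estimate behind \eqref{main} has the following consequences, all for $m\geq 2n+3$.

\noindent\textsl{(i)} For every positive definite $T$, either $A(S,T)=0$ or $A(S,T)\asymp_S(\det T)^{(m-n-1)/2}$. This is false for $m=2n+2$. See Theorem~\ref{gap} and Remark~\ref{sharp}.

\noindent\textsl{(ii)} For $n\geq2$ the local--global principle may fail for infinitely many classes of $T$. We show that the set of represented forms nevertheless has a finite description. There is a computable integer $N$ such that the representability of a reduced $T$ depends only on $T$ modulo $N$ and on the numbers $\min(t_i,N)$. See Theorem~\ref{period}.

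\noindent\textsl{(iii)} The form $S$ is called \emph{$n$-regular} if it represents every $n$-ary form which it represents locally. We show that one algorithm, with input $n$ and $S$, decides whether this is the case. It is also decidable whether two forms represent the same $n$-ary forms. See Corollary~\ref{decide}. Smaller values of $m$ are not treated here.

\subsection*{The method and the plan of the paper:} As in Hecke's and Raghavan's arguments, we integrate the theta series over $Z=X+iT^{-1}$. The series is large where a certain symplectic lattice attached to $Z$ has a short isotropic sublattice $W$. When $T$ has short vectors, the largest contributions to the integral of the absolute value come from those $W$ which meet the Lagrangian at infinity, and they can exceed the expected main term by a power of $\det T$.

We remove them with the operator $\det(\partial/\partial Z)$, which only multiplies the $T$-th Fourier coefficient by a constant times $\det T$ (Section~\ref{s:cayley}). The use of differential operators to get rid of singular terms goes back to Maa{\ss} \cite{Ma}; in \cite{BD} such operators are applied to Fourier--Jacobi coefficients in degree $2$. We take from \cite{BD} this idea and the shape of the main term, but none of its estimates.

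The remaining $W$ are grouped according to a sublattice $B$ of $(\mf Z^n,T)$, and the resulting sums are bounded in Section~\ref{s:sums}. Those $B$ which lie in the span of the first $j$ basis vectors give $M_j(S,T)$ (Section~\ref{s:eis}), and the others give the error term (Section~\ref{s:est}). The applications are in Section~\ref{s:appl}. There we fix the short vectors of $T$ and treat the long ones by a local--global principle, a device familiar from the finiteness theorem of Kim, Kim and Oh \cite{KKO}.

\section{Notation and preliminaries}

\subsection{General notation}
We write $\Lambda_n$ for the lattice of half-integral symmetric matrices of size $n$, and $\Lambda_n^+$ for its positive definite elements. For a square matrix $M$ we put $e(M):=\exp(2\pi i\tr M)$. Empty determinants equal $1$. Throughout,
\[ S\in\Lambda_m^+,\qquad m\geq 2n+3,\qquad k:=m/2,\qquad 0<\kappa<(k-n-1)/2. \]
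Implied constants may depend on $S$, $n$ and $\kappa$, but never on $T$ or $Z$. All of them are effectively computable.

We normalize Lebesgue measure on $\Sym_n(\mf R)$ so that $\Lambda_n$ has covolume $1$ when the variable is $T$, and so that $\Sym_n(\mf Z)$ has covolume $1$ when it is $X$. The image of Lebesgue measure on $\mf R^{m\times n}$ under $x\mapsto S[x]$ has the density $c_n(\det T)^{k-(n+1)/2}$ on the positive cone, where
\begin{equation}\label{cn}
c_n:=(2\sqrt\pi)^{-n(n-1)/2}\,\pi^{kn}(\det S)^{-n/2}\prod_{i=0}^{n-1}\Gamma(k-i/2)^{-1}.
\end{equation}

\subsection{Reduced forms and sublattices}
By the \emph{norm} of a vector we mean the value of the quadratic form on it. The quotient of a positive definite lattice by a primitive sublattice carries the norm given by orthogonal projection. We write $\det B$ for the Gram determinant of a lattice $B$ and $\mu(B)$ for its minimum, with $\mu(0)=\infty$.

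Let $T\in\Lambda_n^+$. We give the lattice $\mf Z^n$ of columns the form $T$, and the dual lattice of rows the form $T^{-1}$. Every sublattice $B$ of columns has $\det B\gg1$. If $B$ is primitive and $B^\circ$ is its annihilator in the lattice of rows, then
\begin{equation}\label{dual}
\det B^\circ=\det B/\det T .
\end{equation}
This identity holds for any real positive definite $T$. We let $L_l$ be the span of the first $l$ unit columns.

We need the following facts on Minkowski reduction \cite[Ch.~12]{Ca}. The reduced matrices in $\Lambda_n^+$ are cut out of $\Lambda_n$ by a computable finite list of linear inequalities with integer coefficients. If $T=(t_{il})$ is reduced and $t_i:=t_{ii}$, then each $T_j$ is reduced and
\begin{equation}\label{red}
1\leq t_1\leq\dots\leq t_n,\qquad |2t_{il}|\leq t_i\quad(i<l),\qquad T\asymp\diag(t_1,\dots,t_n).
\end{equation}

\subsection{Isotropic lattices}
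Let $\mf H_n$ be the Siegel upper half space and $\Gamma_n=\mathrm{Sp}(n,\mf Z)$. The symplectic group acts from the right on rows $(c,d)\in\mf R^n\times\mf R^n$ and preserves the alternating form with matrix $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $Z=X+iY\in\mf H_n$ put
\[ Q_Z(c,d):=cYc^t+(cX+d)Y^{-1}(cX+d)^t . \]
Then $Q_{\gamma\langle Z\rangle}(v)=Q_Z(v\gamma)$ for every real symplectic $\gamma$.

An \emph{isotropic lattice} will mean a primitive totally isotropic sublattice $W\subset\mf Z^{2n}$, possibly zero. The group $\Gamma_n$ is transitive on those of a given rank. We write $H_Z(W)$ for the square root of the determinant of $Q_Z$ on $W$. For $W'\subset W$ we let $\lambda_Z(W/W')$ be the least $\lambda\geq0$ such that the vectors of norm at most $\lambda$ in $W/W'$ span it over $\mf Q$.

Put $W_\infty:=\{(0,d)\mid d\in\mf Z^n\}$. We call $W$ \emph{transversal} if $W\cap W_\infty=0$. In that case
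\[ B(W):=\{u\in\mf Z^n\mid cu=0\text{ for all }(c,d)\in W\} \]
is a primitive lattice of columns of rank $n-\rk W$.

\subsection{The theta series at the cusps}\label{s:theta}
The series
\[ \theta(Z):=\sum_{x\in\mf Z^{m\times n}}e(S[x]Z)=\sum_{T}A(S,T)\,e(TZ) \]
is a modular form of weight $k$ for a congruence subgroup, with a multiplier of finite order (see \cite{Fr}). Hence there is an integer $N_0$ with the following property. For $\gamma=\left(\begin{smallmatrix}*&*\\C&D\end{smallmatrix}\right)\in\Gamma_n$ and any branch of $\det(CZ+D)^{-k}$,
\begin{equation}\label{expand}
\theta=\sum_{U\in N_0^{-1}\Lambda_n,\ U\geq0}a_\gamma(U)\,\varepsilon_{U,\gamma},\qquad \varepsilon_{U,\gamma}(Z):=\det(CZ+D)^{-k}e(U\gamma\langle Z\rangle).
\end{equation}
Up to factors of modulus one there are only finitely many sequences $a_\gamma$, and Cauchy's estimate gives, for each $\eta>0$,
\begin{equation}\label{coef}
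a_\gamma(U)\ll_\eta\exp(\eta\tr U).
\end{equation}
To a term of \eqref{expand} we attach the isotropic lattice
\[ W(U,\gamma):=\{(0,d)\gamma\mid d\in\mf Z^n,\ dU=0\}\subset W_\infty\gamma . \]
Let $\theta_\gamma^W$ be the sum of the terms with $W(U,\gamma)=W$. For an isotropic lattice $W'$ and any $\gamma$ with $W'\subset W_\infty\gamma$ we put
\begin{equation}\label{thetaW}
\theta_{W'}:=\sum_{W'\subset W\subset W_\infty\gamma}\theta_\gamma^W .
\end{equation}
In particular $\theta_0=\theta$.

This is a version of Siegel's $\Phi$-operator, and it does not depend on $\gamma$. To see this, let the rows of $w$ be a basis of $W'\otimes\mf R$ and put $g_y:=1+iyJw^tw$ for $y\geq0$. If $w=(0,d)\gamma$, then $\gamma g_y\gamma^{-1}$ is the translation by $iy\,d^td$. So the weight $k$ action of $g_y$ multiplies $\varepsilon_{U,\gamma}$ by $\exp(-2\pi y\tr(dUd^t))$. If $(C_y,D_y)$ denotes the lower half of $g_y$, we get
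\begin{equation}\label{limit}
\theta_{W'}(Z)=\lim_{y\to\infty}\det(C_yZ+D_y)^{-k}\,\theta(g_y\langle Z\rangle),
\end{equation}
where the branch is continuous in $y$ and equals $1$ at $y=0$.

\section{The operator $\det(\partial/\partial Z)$ and the growth of the theta series}\label{s:cayley}

Let $\nabla$ be the matrix with entries $\frac12(1+\delta_{il})\,\partial/\partial z_{il}$ and put $\partial:=\det\nabla$, so that
\begin{equation}\label{cayley}
\partial\,e(TZ)=(2\pi i)^n\det T\cdot e(TZ).
\end{equation}
For a holomorphic function $F$ on $\mf H_n$ we write
\[ \|F\|_Z:=(\det Y)^{k/2+1}|\partial F(Z)| . \]

\subsection{A vanishing result}
\begin{lem}\label{kill}
If $W(U,\gamma)$ is not transversal, then $\partial\varepsilon_{U,\gamma}=0$.
\end{lem}

\begin{proof}
There is a row $d\neq0$ with $dU=0$ and $dC=0$. Put $u:=dD$. Then $u\neq0$ and $u(CZ+D)^{-1}=d$ for all $Z$. We differentiate in the direction $\Delta=u^tv+v^tu$, where $v$ is any row. The derivative of $\gamma\langle Z\rangle$ is
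\[ \Delta[(CZ+D)^{-1}]=d^tv_1+v_1^td,\qquad v_1:=v(CZ+D)^{-1}, \]
and its trace against $U$ is zero. Since $(CZ+D)^{-1}C$ is symmetric, the logarithmic derivative of $\det(CZ+D)$ is
\[ \tr\big((CZ+D)^{-1}C\Delta\big)=2\,dCv^t=0 . \]
Thus the row of operators $u\nabla$ annihilates $\varepsilon_{U,\gamma}$. Multiplying by the adjugate of $\nabla$, we see that $\partial$ does so too.
\end{proof}

\subsection{Bounds for the remaining terms}
\begin{lem}\label{cauchy}
With $Y':=\im\gamma\langle Z\rangle$ we have
$\|\varepsilon_{U,\gamma}\|_Z\ll(\det Y')^{k/2}\exp(-\pi\tr UY')$.
\end{lem}

\begin{proof}
Let $\tilde Z=Z+Y^{1/2}\Omega Y^{1/2}$ with $\Omega$ complex symmetric. If $\Omega$ lies in a small polydisc about $0$ which depends only on $n$, then $\frac12Q_Z\leq Q_{\tilde Z}\leq2Q_Z$; by equivariance it is enough to check this for $Z=i1_n$. Now $Y'^{-1}$ is the Gram matrix of the rows of $(C,D)$ for $Q_Z$. So the corresponding matrix $\tilde Y'$ for $\tilde Z$ satisfies $\frac12Y'\leq\tilde Y'\leq2Y'$, and likewise $\frac12Y\leq\tilde Y\leq2Y$. Since $|\det(C\tilde Z+D)|^{-2}=\det\tilde Y'/\det\tilde Y$, we get
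\[ |\varepsilon_{U,\gamma}(\tilde Z)|\ll(\det Y'/\det Y)^{k/2}\exp(-\pi\tr UY') \]
on the polydisc. The operator $\partial$ in the variable $\Omega$ is $\det Y$ times the operator $\partial$ in the variable $\tilde Z$, and Cauchy's estimate finishes the proof.
\end{proof}

Fix $\delta>0$ such that the imaginary part is at least $\delta$ times the identity on Siegel's fundamental domains of all degrees up to $n$ (see \cite{Fr}). Let $W'$ be an isotropic lattice of rank $n-h$. We call $\gamma\in\Gamma_n$ \emph{adapted} to $(Z,W')$ if
\[ W'=\{(0,d)\gamma\mid d\in\mf Z^n,\ d_1=\dots=d_h=0\} \]
and the upper left $h\times h$ block $Y_1'$ of $Y'=\im\gamma\langle Z\rangle$ satisfies $Y_1'\geq\delta1_h$. Such a $\gamma$ exists: choose one with the first property and multiply it from the left by a suitable element of $\Gamma_h\subset\Gamma_n$. If $\gamma$ is adapted to $(Z,0)$, then $Q_Z((c,d)\gamma)\geq cY'c^t$ shows that
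\begin{equation}\label{outside}
Q_Z(v)\geq\delta\qquad\text{for all }v\in\mf Z^{2n}\setminus W_\infty\gamma .
\end{equation}

\begin{prop}\label{point}
Let $\gamma$ be adapted to $(Z,W')$ and let $W'\subset W\subset W_\infty\gamma$. Then $\partial\theta^W_\gamma=0$ unless $W$ is transversal, and in any case
\[ \|\theta^W_\gamma\|_Z\ll H_Z(W)^{-k}\big(1+\lambda_Z(W/W')\big)^{-n^2}. \]
\end{prop}

\begin{proof}
The first assertion is Lemma~\ref{kill}. Let $W(U,\gamma)=W$. Then $U=\diag(U_1,0)$ with $U_1$ of size $h$, and so
\[ \tau:=\tr UY'=\tr U_1Y_1'\geq\delta\tr U. \]
Write $U=PU_0P^t$ with $P\in\mf Z^{n\times r}$ primitive and $U_0\in N_0^{-1}\Lambda_r^+$. As $\det U_0\gg1$, the inequality between the arithmetic and geometric means gives $\det Y'[P]\ll(1+\tau)^n$. By \eqref{dual} we have $H_Z(W)^2=\det Y'[P]/\det Y'$. Hence
\[ (\det Y')^{k/2}\ll H_Z(W)^{-k}(1+\tau)^{nk/2}. \]

The lattice $W/W'$ is isometric to $\{d\in\mf Z^h\mid dU_1=0\}$ with the form $Y_1'^{-1}\leq\delta^{-1}1_h$. The matrix $2N_0U_1$ is integral with entries $O(\tau)$. So Cramer's rule gives $\lambda_Z(W/W')\ll(1+\tau)^{2n}$. By Lemma~\ref{cauchy} we now have
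\[ \|\varepsilon_{U,\gamma}\|_Z\ll H_Z(W)^{-k}\big(1+\lambda_Z(W/W')\big)^{-n^2}\exp(-2\delta\tr U). \]
It remains to use \eqref{coef} with $\eta=\delta$ and to sum over $U$.
\end{proof}

\section{Sums over isotropic lattices}\label{s:sums}

In this section $T\in\Lambda_n^+$ and $Z=X+iY$ with $Y=T^{-1}$.

\subsection{The lattices $W$ with given $B(W)$}
For $R\in\mf Q^{h\times l}$ let $\nu(R)$ be the index in $\mf Z^h$ of the lattice $K(R):=\{c\in\mf Z^h\mid cR\in\mf Z^l\}$.

\begin{lem}\label{count}
The number of matrices $R=(R_1,R_2)$ modulo $1$ with $R_1\in\Sym_h(\mf Q)$, $R_2\in\mf Q^{h\times r}$ and $\nu(R)=q$ is $O_\epsilon(q^{h+r+\epsilon})$.
\end{lem}

\begin{proof}
Let $q_1\mid\dots\mid q_h$ be the elementary divisors of $K(R)$. There are $O(q^\epsilon)$ choices for them. The number of lattices with these elementary divisors is $\ll q^\epsilon\prod_aq_a^{2a-h-1}$, by \cite[Ch.~V, (2.9)]{Mac}. For a given lattice we may change the basis so that it becomes $\bigoplus_a q_a\mf Z$. The entries in row $a$ of $R$ then have denominators dividing $q_a$, and by symmetry there are at most $\prod_aq_a^{h-a+1+r}$ choices for $R$. The product of the two counts is $\ll q^\epsilon\prod_aq_a^{a+r}\leq q^{h+r+\epsilon}$.
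\end{proof}

\begin{prop}\label{integral}
Let $B\subset\mf Z^n$ be primitive of rank $r$, and let $W$ run over the transversal lattices with $B(W)=B$.
\begin{enumerate}
\item[(a)] For $\sigma>n+1$,
\[ \int_{X\bmod1}\sum_WH_Z(W)^{-\sigma}\,dX\ll_\sigma(\det T)^{(\sigma-n-1)/2}(\det B)^{-(\sigma-r-1)/2}. \]
\item[(b)] For each such $W$ and each $c\in B^\circ$ there is a vector $w\in W$ whose first component is a positive multiple of $c$ and which satisfies
\[ Q_Z(w)\leq cYc^t\cdot H_Z(W)^2\det T/\det B. \]
\end{enumerate}
\end{prop}

\begin{proof}
The case $r=n$ is trivial. Put $h:=n-r$. Using $\GL(n,\mf Z)$ we may assume that $B^\circ=\mf Z^h\times0$. Let $Y_1$ be the upper left $h\times h$ block of $Y$, so that $\det Y_1=\det B/\det T$. Let $X^*$ consist of the first $h$ rows of $X$. The lattices $W$ correspond bijectively to the matrices $R=(R_1,R_2)$ with $R_1\in\Sym_h(\mf Q)$ and $R_2\in\mf Q^{h\times r}$, through $W=\{((c,0),-cR)\mid c\in K(R)\}$. We have
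\[ H_Z(W)^2=\nu(R)^2\det M,\qquad M:=Y_1+(X^*-R)Y^{-1}(X^*-R)^t . \]
From $M\geq Y_1$ we get $M\leq(\det M/\det Y_1)Y_1$. This gives (b) with $w=\nu(R)((c,0),-cR)$.

After unfolding, the integral in (a) becomes
\[ \sum_{R\bmod1}\nu(R)^{-\sigma}\cdot\int\det\big(Y_1+X^*Y^{-1}X^{*t}\big)^{-\sigma/2}\,dX^* , \]
where $X^*$ runs over $\Sym_h(\mf R)\times\mf R^{h\times r}$. The series converges by Lemma~\ref{count}. Write $Y=GG^t$ with $G$ lower triangular, with diagonal blocks $G_1$ and $G_4$ of sizes $h$ and $r$. The substitution $X=G\Xi G^t$ gives $X^*=G_1\Xi^*G^t$, and this map has the Jacobian
\[ |\det G|^{n+1}|\det G_4|^{-r-1}=(\det Y)^{h/2}(\det Y_1)^{(r+1)/2}. \]
So the last integral is $(\det Y)^{h/2}(\det Y_1)^{-(\sigma-r-1)/2}$ times
\[ \int\det(1+\Xi^*\Xi^{*t})^{-\sigma/2}d\Xi^*=\int\det(1+\Xi_1^2)^{-(\sigma-r)/2}d\Xi_1\int\det(1+\Xi_2\Xi_2^t)^{-\sigma/2}d\Xi_2 . \]
The two integrals on the right, over $\Sym_h(\mf R)$ and $\mf R^{h\times r}$, converge for $\sigma>n$ by \cite[Ch.~II]{Hua}. This proves (a).
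\end{proof}

\subsection{The sum over $B$}
For primitive lattices $B\subset B'\subset\mf Z^n$ we put
\[ \omega(B'/B):=\min\big(1,\mu(B'/B)\big)^{n^2}. \]

\begin{lem}\label{cutoff}
If $W'\subset W$ are transversal, then $(1+\lambda_Z(W/W'))^{-n^2}\leq\omega(B(W')/B(W))$.
\end{lem}

\begin{proof}
Put $B=B(W)$ and $B'=B(W')$. Since $cYc^t\leq Q_Z(c,d)$, the map $(c,d)\mapsto c$ embeds $W/W'$ with finite index in $B^\circ/B'^\circ$ and does not increase norms. The latter lattice is the dual of $B'/B$. So each non-zero vector of $B'/B$ has a non-zero integral pairing with some vector of norm at most $\lambda_Z(W/W')$. If $B\neq B'$, this gives $\mu(B'/B)\lambda_Z(W/W')\geq1$. If $B=B'$, there is nothing to prove.
\end{proof}

Without the weights $\omega$ the next sum would diverge for $n\geq2$.

\begin{prop}\label{sublattice}
Let $T$ be reduced and $0\leq j\leq n$. Then
\[ \sum_{B\subset L_j}\omega(L_j/B)\,(\det B)^{-(j-\rk B)/2}\ll1, \]
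where $B$ runs over the primitive sublattices. Moreover $\det B\gg t_{j+1}$ for every primitive $B\not\subset L_j$.
\end{prop}

\begin{proof}
For $B\neq0$ let $l=l(B)$ be the least index with $B\subset L_l$, and put $B^-:=B\cap L_{l-1}$. Then $B/B^-$ has rank one. Its generator has a non-zero image in $L_l/L_{l-1}$, so
\begin{equation}\label{step}
\det B/\det B^-\geq\det T_l/\det T_{l-1}\gg t_l .
\end{equation}
This proves the last assertion.

Define $\omega^*(0):=1$ and $\omega^*(B):=\omega^*(B^-)\min(1,\det T_{l(B)}/\det B)$. If $B\subset L_j$ and $l\leq j$, then $L_l/(B\cap L_l)$ embeds in $L_j/B$ without increase of norms. Hermite's inequality therefore gives
\[ \det T_l/\det(B\cap L_l)\gg\min\big(1,\mu(L_j/B)\big)^n . \]
As $\omega^*(B)$ has at most $n$ factors, we get $\omega(L_j/B)\ll\omega^*(B)$. So it suffices to bound
\[ \Sigma_l:=\sum_{B\subset L_l}\omega^*(B)(\det B)^{-(l-\rk B)/2}. \]
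We have $\Sigma_0=1$, and we claim that $\Sigma_l\ll\Sigma_{l-1}$.

The terms with $B\subset L_{l-1}$ contribute $O(\Sigma_{l-1})$, because $\det B\gg1$. For the other terms fix $B^-\subset L_{l-1}$, say of rank $r-1$ and determinant $b$. Then $B$ is determined by a vector of norm $\det B/b$ in $L_l/B^-$. This lattice has rank $l-r+1$ and determinant $\det T_l/b$, and it is generated by vectors of norm at most $t_l$. For $\beta\gg t_l$ it therefore contains $O(\beta^{(l-r+1)/2}(b/\det T_l)^{1/2})$ vectors of norm at most $\beta$. In view of \eqref{step}, the number of $B$ with $\Delta\leq\det B<2\Delta$ is
\[ \ll\Delta^{(l-r+1)/2}\,b^{-(l-r)/2}(\det T_l)^{-1/2}. \]
We let $\Delta$ run over the powers of $2$. The total contribution of $B^-$ is then
\[ \ll\omega^*(B^-)\,b^{-(l-r)/2}\sum_\Delta\Big(\frac{\Delta}{\det T_l}\Big)^{1/2}\min\Big(1,\frac{\det T_l}{\Delta}\Big)\ll\omega^*(B^-)\,b^{-(l-r)/2}. \]
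The right side is the term of $B^-$ in $\Sigma_{l-1}$, and the claim follows.
\end{proof}

\section{The main term}\label{s:eis}

Fix $0\leq j\leq n-1$ and put $s:=n-j$. We write $m\times n$ matrices as $x=(x',x'')$, where $x'$ has $j$ columns. Let $\mc R$ be the space of rational symmetric matrices
\[ R=\begin{pmatrix}0&R_2\\R_2^t&R_4\end{pmatrix},\qquad R_2\in\mf Q^{j\times s},\quad R_4\in\Sym_s(\mf Q). \]
Its dimension is $f:=js+s(s+1)/2$. The \emph{order} of $R$ is the least $q\geq1$ such that $qR$ is integral. For integral $x'$ we put
\[ G(x',R):=q^{-ms}\sum_{x''\bmod q}e\big(S[(x',x'')]R\big). \]

\subsection{The singular series}
In this subsection and the next, $x'\in\mf Z^{m\times j}$ is fixed of rank $j$, implied constants may depend on $x'$, and $T$ runs over matrices with $T_j=S[x']$. By orthogonality of characters,
\begin{align*}
\alpha(q;x',T)&:=q^{f-ms}\,\#\{x''\bmod q\mid S[(x',x'')]\equiv T\bmod q\Lambda_n\}\\
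&\phantom{:}=\sum_{R\bmod1,\ qR\equiv0}G(x',R)\,e(-TR).
\end{align*}
This is a multiplicative function of $q$. We define $\alpha_p(x',T):=\lim_{\ell\to\infty}\alpha(p^\ell;x',T)$.

\begin{lem}\label{gauss}
For $P\geq1$, the sum of $|G(x',R)|$ over the classes $R\in\mc R$ modulo $1$ of order greater than $P$ is $O(P^{-1/3})$.
\end{lem}

\begin{proof}
Put $K=K(R_4)$ and $\nu=\nu(R_4)$. Squaring the Gauss sum, we see that $|G(x',R)|^2$ is at most the density of those $y\in\mf Z^{m\times s}$ for which $2SyR_4$ is integral. Hence $G(x',R)\ll\nu^{-k}$.

Replacing $x''$ by $x''+uc$, with a column $u\in\mf Z^m$ and a row $c\in K$, multiplies each term of the sum by $e(2u^tSx'R_2c^t)$. The rows $2u^tSx'$ form a lattice of finite index $\iota$ in $\mf Z^j$. So $G(x',R)=0$ unless $R_2$ pairs this lattice integrally with $K$. For given $R_4$ this leaves $\iota^s\nu^j$ classes $R_2$, and for these the order of $R$ divides $\iota\nu$. By Lemma~\ref{count} the sum in question is
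\[ \ll\sum_{\nu>P/\iota}\nu^{s+j-k+\epsilon}, \]
and $s+j-k=n-k\leq-3/2$.
\end{proof}

It follows that the limits $\alpha_p(x',T)$ exist and that, uniformly in $T$,
\begin{equation}\label{tails}
\alpha_p(x',T)-\alpha(p^\ell;x',T)\ll p^{-\ell/3},\qquad\sum_{p>P}|\alpha_p(x',T)-1|\ll P^{-1/3}.
\end{equation}
Moreover
\begin{equation}\label{euler}
\mathfrak S(x',T):=\sum_{R\bmod1}G(x',R)\,e(-TR)=\prod_p\alpha_p(x',T).
\end{equation}

\subsection{A lower bound for the singular series}
We say that $x'$ \emph{extends locally} to $T$ if for every prime $p$ there is $x''\in\mf Z_p^{m\times s}$ with $S[(x',x'')]=T$.

\begin{lem}\label{rank}
For every $x''\in\mf Z_p^{m\times s}$ there is $y''\in\mf Z_p^{m\times s}$ such that $(x',y'')$ has rank $n$ and $S[(x',y'')]=S[(x',x'')]$.
\end{lem}

\begin{proof}
Let $V\subset\mf Q_p^m$ be the span of the columns of $(x',x'')$, and suppose that $\dim V\leq n-1$. Since $x'$ has rank $j$, some column of $x''$ lies in the span of the other columns of $(x',x'')$. The quadratic space $V^\perp/(V\cap V^\perp)$ is non-degenerate of dimension at least $m-2(n-1)\geq5$, hence isotropic. So there is an integral vector $z\in V^\perp\setminus V$ with $S[z]=0$. Adding $z$ to the column in question raises the rank and does not change the Gram matrix. We repeat this until the rank is $n$.
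\end{proof}

\begin{prop}\label{local}
One can compute a number $c(x')>0$ and an integer $N(x')\geq1$ with the following properties. If $x'$ extends locally to $T$, then $\mathfrak S(x',T)\geq c(x')$. Otherwise $\mathfrak S(x',T)=0$. Which case occurs depends only on $T$ modulo $N(x')\Lambda_n$.
\end{prop}

\begin{proof}
Let $\Omega_p$ be the image of $\mf Z_p^{m\times s}$ under $\psi\colon x''\mapsto S[(x',x'')]$. It is a compact subset of $\{T\in\Lambda_n\otimes\mf Z_p\mid T_j=S[x']\}\cong\mf Z_p^f$. By \eqref{tails}, $\alpha_p(x',\cdot)$ is a continuous function on this space. It is the density of the image of Haar measure under $\psi$, and it vanishes outside $\Omega_p$. By Lemma~\ref{rank}, each point of $\Omega_p$ has a preimage $y''$ such that $(x',y'')$ has rank $n$. The differential of $\psi$ at $y''$ is surjective, so the density at that point is positive. By compactness $\alpha_p(x',\cdot)$ has a positive minimum on $\Omega_p$.

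Let $\eta_\ell>0$ be the explicit bound in the first estimate of \eqref{tails}. The function $\alpha(p^\ell;x',\cdot)$ is non-zero exactly on the classes modulo $p^\ell$ which meet $\Omega_p$. For large $\ell$ all its non-zero values therefore exceed $2\eta_\ell$, and such an $\ell$ can be found by trial. On these classes we then have $\alpha_p\geq\eta_\ell$, so $\Omega_p$ is their union.

Finally choose $P$ so that the second sum in \eqref{tails} is at most $1/2$. The primes $p>P$ impose no condition on $T$, and their product is at least $1/2$. We apply the preceding paragraph to the primes $p\leq P$.
\end{proof}

\subsection{The Eisenstein part of the theta series}
The transversal lattices $W$ with $B(W)=L_j$ are the lattices
\[ W_R:=\mf Z^{2n}\cap\{(c,-cR)\mid c\in\mf Q^n,\ c_1=\dots=c_j=0\}\qquad(R\in\mc R). \]

\begin{lem}\label{major}
For $R\in\mc R$ we have
\[ \theta_{W_R}(Z)=\sum_{x'\in\mf Z^{m\times j}}G(x',R)\int_{\mf R^{m\times s}}e\big(S[(x',\xi)](Z-R)\big)\,d\xi . \]
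\end{lem}

\begin{proof}
Write $Z-R=\left(\begin{smallmatrix}Z_1&Z_2\\Z_2^t&Z_4\end{smallmatrix}\right)$, and put $Z_0:=Z_1-Z_2Z_4^{-1}Z_2^t\in\mf H_j$ and $E:=\diag(0_j,1_s)$. We use \eqref{limit}, taking for $w$ the last $s$ rows of $(1_n,-R)$. Then
\[ \det(C_yZ+D_y)=\det(1-iyZ_4),\qquad g_y\langle Z\rangle=R+Z_y,\qquad Z_y:=\big((Z-R)^{-1}-iyE\big)^{-1}. \]
Put $Z_y^*:=Z_y[\diag(1_j,\sqrt y\,1_s)]$. Its inverse tends to $\diag(Z_0^{-1},-i1_s)$, so $Z_y^*$ tends to the point $\diag(Z_0,i1_s)$ of $\mf H_n$. Now
\[ y^{-ks}\theta(R+Z_y)=\sum_{x'}y^{-ks}\sum_{x''}e\big(S[(x',x'')]R\big)\,e\big(S[(x',x''/\sqrt y)]Z_y^*\big). \]
On each residue class of $x''$ modulo the order of $R$, the inner sum is a Riemann sum, and there is a Gaussian majorant for all large $y$. Hence
\[ \theta_{W_R}(Z)=\det(2S)^{-s/2}\det(-iZ_4)^{-k}\sum_{x'}G(x',R)\,e(S[x']Z_0). \]
Evaluating the Gaussian integrals in the statement gives the same expression.
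\end{proof}

\begin{prop}\label{eis}
Let $T\in\Lambda_n^+$ be reduced and $Z=X+iT^{-1}$. Then $\sum_{R\in\mc R}|\partial\theta_{W_R}(Z)|$ is integrable over $X$ modulo $1$, and
\[ \int_{X\bmod1}\sum_{R\in\mc R}\partial\theta_{W_R}(Z)\,e(-TZ)\,dX=(2\pi i)^n\det T\cdot M_j(S,T). \]
\end{prop}

\begin{proof}
We use \eqref{thetaW} with $\gamma$ adapted to $(Z,W_R)$. Proposition~\ref{point} and Lemma~\ref{cutoff} give
\begin{equation}\label{WR}
\|\theta_{W_R}\|_Z\ll\sum_{W\supset W_R\text{ transversal}}H_Z(W)^{-k}\,\omega(L_j/B(W)).
\end{equation}
A transversal $W$ contains some $W_R$ if and only if $B(W)\subset L_j$, and it then contains exactly one. So the integrability follows from Propositions~\ref{integral}(a) and~\ref{sublattice}.

For integral $R_0\in\mc R$ we have $\theta_{W_{R+R_0}}(Z)=\theta_{W_R}(Z-R_0)$. We may therefore sum over $R$ modulo $1$, integrate the upper left $j\times j$ block of $X$ modulo $1$, and integrate the other entries over $\mf R^f$. We insert Lemma~\ref{major}. The first integration selects those $x'$ with $S[x']=T_j$.

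The real orthogonal group of $S$ is transitive on the real solutions of $S[x']=T_j$. Hence the image of $d\xi$ under $\xi\mapsto T'=S[(x',\xi)]$ has the density
\[ \frac{c_n(\det T')^{k-(n+1)/2}}{c_j(\det T_j)^{k-(j+1)/2}} \]
on the positive definite $T'$ with $T'_j=T_j$. Extended by zero, this is a continuous function on $\mf R^f$. By \eqref{cayley} and Fourier inversion, the class of $R$ contributes
\[ (2\pi i)^n\det T\cdot\frac{c_n(\det T)^{k-(n+1)/2}}{c_j(\det T_j)^{k-(j+1)/2}}\sum_{S[x']=T_j}G(x',R)\,e(-TR). \]
Summing over $R$ and using \eqref{euler}, we arrive at \eqref{Mj}.
\end{proof}

\section{A uniform estimate for the error term}\label{s:est}

\begin{thm}\label{uniform}
For every reduced $T\in\Lambda_n^+$ and $0\leq j\leq n-1$ we have
\[ A(S,T)\ll(\det T)^{k-(n+1)/2}\qquad\text{and}\qquad A(S,T)-M_j(S,T)\ll(\det T)^{k-(n+1)/2}\,t_{j+1}^{-\kappa}. \]
\end{thm}

\begin{proof}
Let $Z=X+iT^{-1}$, so that $|e(-TZ)|=e^{2\pi n}$. By \eqref{cayley},
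\begin{equation}\label{fourier}
\int_{X\bmod1}\partial\theta(Z)\,e(-TZ)\,dX=(2\pi i)^n\det T\cdot A(S,T).
\end{equation}
In the rest of the proof $W$ denotes a transversal lattice. For a primitive $B\subset\mf Z^n$ put
\[ I(B):=(\det T)^{(k-n-1)/2}(\det B)^{-(k-\rk B-1)/2}. \]
Proposition~\ref{point} with $W'=0$, Lemma~\ref{cutoff} and Propositions~\ref{integral}(a) and~\ref{sublattice} give
\[ \int_{X\bmod1}\|\theta\|_Z\,dX\ll\sum_B\omega(\mf Z^n/B)\,I(B)\ll(\det T)^{(k-n-1)/2}. \]
With \eqref{fourier} this proves the first estimate.

For the second, fix $Z$ and let $\gamma$ be adapted to $(Z,0)$. If $W_R\subset W_\infty\gamma$, we may compute $\theta_{W_R}$ from \eqref{thetaW} with this $\gamma$. Each $W$ with $B(W)\subset L_j$ contains exactly one $W_R$, and the non-transversal terms are annihilated by $\partial$. So for almost all $X$,
\begin{equation}\label{split}
\partial\theta(Z)-\sum_{R\in\mc R}\partial\theta_{W_R}(Z)=\sum_{\substack{W\subset W_\infty\gamma\\B(W)\not\subset L_j}}\partial\theta_\gamma^W(Z)-\sum_{\substack{R\in\mc R\\W_R\not\subset W_\infty\gamma}}\partial\theta_{W_R}(Z).
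\end{equation}
We multiply by $(\det Y)^{k/2+1}$. By \eqref{fourier} and Proposition~\ref{eis}, it suffices to find for each sum on the right a majorant whose integral is $O((\det T)^{(k-n-1)/2}t_{j+1}^{-\kappa})$.

\subsubsection*{The first sum}
A majorant is a constant times $\sum_{B(W)\not\subset L_j}H_Z(W)^{-k}\omega(\mf Z^n/B(W))$. Here $\det B(W)\gg t_{j+1}$. By Propositions~\ref{integral}(a) and~\ref{sublattice}, its integral is
\[ \ll\sum_{B\not\subset L_j}\omega(\mf Z^n/B)\,I(B)\ll(\det T)^{(k-n-1)/2}\,t_{j+1}^{-(k-n-1)/2}. \]

\subsubsection*{The second sum}
Let $W_R\not\subset W_\infty\gamma$, let $W\supset W_R$, and put $B=B(W)$. We apply Proposition~\ref{integral}(b) to the unit rows $c$ with indices $j+1,\dots,n$. For these, $cYc^t\ll t_{j+1}^{-1}$ by \eqref{red}. The resulting vectors lie in $W_R$ and span it over $\mf Q$, so one of them is outside $W_\infty\gamma$. By \eqref{outside},
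\[ H_Z(W)^2\gg t_{j+1}\det B/\det T . \]
Put $\sigma:=k-2\kappa>n+1$. In view of \eqref{WR}, a majorant is a constant times
\[ \sum_{B\subset L_j}\omega(L_j/B)\Big(\frac{\det T}{t_{j+1}\det B}\Big)^{\kappa}\sum_{B(W)=B}H_Z(W)^{-\sigma}. \]
By the same two propositions, its integral is
\[ \ll t_{j+1}^{-\kappa}\sum_{B\subset L_j}\omega(L_j/B)\,I(B)\ll(\det T)^{(k-n-1)/2}\,t_{j+1}^{-\kappa}. \qedhere \]
\end{proof}

\section{Some applications}\label{s:appl}

\subsection{The order of magnitude of $A(S,T)$}
Given numbers $C_1,\dots,C_n$ and a reduced $T$, let $j(T)$ be the largest $j\in\{0,\dots,n\}$ such that $t_i<C_i$ for all $i\leq j$. By \eqref{red} there are only finitely many possibilities for the block $T_{j(T)}$.

\begin{thm}\label{gap}
Let $S\in\Lambda_m^+$ with $m\geq2n+3$.
\begin{enumerate}
\item[(a)] One can compute $C_1,\dots,C_n$ such that a reduced $T\in\Lambda_n^+$ with $j(T)<n$ is represented by $S$ if and only if some representation of $T_{j(T)}$ by $S$ extends locally to $T$.
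\item[(b)] For every $T\in\Lambda_n^+$ with $A(S,T)\neq0$ we have $A(S,T)\asymp(\det T)^{(m-n-1)/2}$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $0\leq j<n$ and that $C_1,\dots,C_j$ have been chosen. There are finitely many $x'\in\mf Z^{m\times j}$ for which $S[x']$ is positive definite and reduced with $i$-th diagonal entry less than $C_i$ for all $i$. By Proposition~\ref{local} we can compute $\eta_j>0$ such that, whenever $t_i<C_i$ for all $i\leq j$,
\[ M_j(S,T)\geq\eta_j(\det T)^{k-(n+1)/2} \]
if some representation of $T_j$ extends locally to $T$. Choose $C_{j+1}$ so large that for $t_{j+1}\geq C_{j+1}$ the error in Theorem~\ref{uniform} is at most half of this bound.

Now let $j(T)=j<n$, so that $t_{j+1}\geq C_{j+1}$. If no representation of $T_j$ extends locally, then plainly $A(S,T)=0$. Otherwise $A(S,T)\geq\frac12\eta_j(\det T)^{k-(n+1)/2}$. This proves (a). In (b) we may assume $T$ to be reduced. The lower bound follows because only finitely many $T$ have $j(T)=n$, and the upper bound is part of Theorem~\ref{uniform}.
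\end{proof}

\begin{rmk}\label{sharp}
Part (b) fails for $m=2n+2$, for a well known local reason. Take $S=\diag(1_{2n-1},2,5,10)$ and $T=5^{2\ell}1_n$, which is represented by $S$. By Siegel's theorem, $A(S,T)\ll(\det T)^{(m-n-1)/2}\prod_p\alpha_p(T)$, and the factors with $p\neq5$ do not depend on $\ell$. In terms of the primitive densities $\alpha_5^*$, which are bounded, one has
\[ \alpha_5(T)=\sum_G(\det G)^{-n-1}\alpha_5^*(T[G^{-1}]), \]
where $G$ runs modulo $\GL(n,\mf Z)$ over the integral matrices whose determinant is a power of $5$ (see \cite[\S5.6]{KiA}). Over $\mf Q_5$ the form $S$ has Witt index $n-1$. By compactness, $\alpha_5^*$ vanishes on all matrices divisible by a certain power of $5$. So only terms with $\det G\gg5^\ell$ occur. As $\sum_G(\det G)^{-n-1}$ converges, $\alpha_5(T)\to0$ as $\ell\to\infty$.
\end{rmk}

\subsection{The asymptotic formula}

\begin{thm}\label{asymp}
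Let $S\in\Lambda_m^+$ with $m\geq2n+3$, and let $0<\kappa<(m-2n-2)/4$. For every reduced $T\in\Lambda_n^+$ and every $0\leq j\leq n-1$,
\[ A(S,T)=M_j(S,T)\left(1+O_{S,\kappa}\big(t_{j+1}^{-\kappa}\big)\right). \]
In particular $A(S,T)=M_{n-1}(S,T)\big(1+O_{S,\kappa}((\det T)^{-\kappa/n})\big)$.
\end{thm}

\begin{proof}
If $M_j(S,T)=0$, then by Proposition~\ref{local} no representation of $T_j$ extends locally, and $A(S,T)=0$. Suppose that $M_j(S,T)>0$. By Theorem~\ref{uniform} it suffices to show that $M_j(S,T)\gg(\det T)^{k-(n+1)/2}$.

Choose $C\geq\max_iC_i$ so large that for $t_{j+1}\geq C$ the error in Theorem~\ref{uniform} is at most half of the lower bound in Theorem~\ref{gap}(b). If $t_{j+1}<C$, there are finitely many possibilities for $T_j$, and Proposition~\ref{local} gives the claim. If $t_{j+1}\geq C$, then $j(T)\leq j$. Some representation of $T_j$ extends locally to $T$, hence so do its first $j(T)$ columns. By Theorem~\ref{gap}(a) the form $T$ is represented, and the claim follows from Theorem~\ref{gap}(b) and the choice of $C$.

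The last assertion holds because $\det T\leq t_n^n$.
\end{proof}

\subsection{The set of represented forms}

\begin{thm}\label{period}
Let $S\in\Lambda_m^+$ with $m\geq2n+3$. One can compute an integer $N\geq1$ with the following property. Let $T,T'\in\Lambda_n^+$ be reduced, and suppose that
\[ T\equiv T'\bmod N\Lambda_n\qquad\text{and}\qquad\min(t_i,N)=\min(t_i',N)\quad(1\leq i\leq n). \]
Then $S$ represents $T$ if and only if it represents $T'$.
\end{thm}

\begin{proof}
Let $N\geq2\max_iC_i$ be a common multiple of the numbers $N(x')$ for the finitely many $x'$ in the proof of Theorem~\ref{gap}. Then $j(T)=j(T')=:j$, and $t_i=t_i'<N/2$ for $i\leq j$. By \eqref{red} and the congruence, $T_j=T_j'$. If $j=n$ we are done. If $j<n$, then by Proposition~\ref{local} the same representations of $T_j$ extend locally to $T$ and to $T'$, and we apply Theorem~\ref{gap}(a).
\end{proof}

\begin{cor}\label{decide}
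There is an algorithm which, given $n$ and positive definite integral forms $S$ and $S'$ in at least $2n+3$ variables, decides each of the following statements.
\begin{enumerate}
\item[(a)] $S$ is $n$-regular.
\item[(b)] $S$ represents every $T\in\Lambda_n^+$.
\item[(c)] $S$ represents every $T\in\Lambda_n^+$ which is represented by $S'$.
\end{enumerate}
It also decides whether they hold up to finitely many classes of exceptions.
\end{cor}

\begin{proof}
Identify $\Lambda_n$ with $\mf Z^{n(n+1)/2}$. The finitely many reduced $T$ with $j(T)=n$ can be tested directly. For the others we use Theorem~\ref{gap}(a), together with the residue classes computed in the proof of Proposition~\ref{local}. This describes the set of reduced $T$ represented by $S$ as an explicit Boolean combination of linear inequalities and congruences. The case $j=0$ of Proposition~\ref{local} does the same for the locally represented $T$.

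Each of (a)--(c) is thus a first-order sentence about $(\mf Z,+,<)$ which we can write down. So is the assertion that the reduced exceptions have bounded entries. Such sentences are decidable by Presburger's theorem \cite{Pr}.
\end{proof}

\begin{rmk}
Let $g(n)$ be the least $g$ such that every sum of squares of integral linear forms in $n$ variables is a sum of $g$ such squares. It has a computable upper bound $G(n)$, see \cite{BCIL}. Let $g\geq2n+3$. We apply Corollary~\ref{decide}(c), in all degrees up to $n$, to the sums of $g$ and of $\max(g,G(n))$ squares. This decides whether $g(n)\leq g$. Hence $\max(g(n),2n+3)$ is a computable function of $n$.
\end{rmk}

\end{document}
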